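\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\bL}{\mathbf L}
\newcommand{\oo}{\mathcal O}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gn}{\mathfrak n}
\newcommand{\Odd}{\operatorname{Odd}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Jac}{\operatorname{Jac}}
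\newcommand{\disc}{\operatorname{disc}}
\newcommand{\hF}{h_{\mathrm F}}

\title{Hilbert's Tenth Problem and Diophantine Stability in Cyclotomic Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The terminology of diophantine definitions is recalled in \S\ref{exist}. We begin with the principal consequence of our results (Theorems \ref{criterion} and \ref{stable}).

\begin{theorem}\label{main}
Let $\bL$ be a real abelian extension of $\Q$, possibly of infinite degree, in which only finitely many primes ramify. Then $\Z$ has a diophantine definition over the \emph{field} $\bL$. No algorithm decides whether a polynomial with integer coefficients has a zero in $\bL$.
\end{theorem}

The theorem applies to the cyclotomic $\Z_p$-extension of $\Q$ for every $p$, and to the real subfield of $\Q(\mu_{m^\infty})$ for every $m$. The corresponding statement for the ring of integers of $\bL$ is known \cite[\S1]{MRS}. For the field itself it was known in finite degree \cite{BB1,BB2}. We know of no earlier naturally occurring algebraic field of infinite degree over which Hilbert's Tenth Problem is unsolvable. See \S\ref{history} for previous work.

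Mazur, Rubin and Shlapentokh \cite{MRS} derive existential definitions over rings of integers from the diophantine stability of one abelian variety. Over fields we use a quantitative form of stability, for all positive quadratic twists of the curve
\[
E:\ Y^2=f(X),\qquad f(X):=X(X-1)(X-64).
\]

Let $\bL/\Q$ be algebraic and unramified outside a finite set of primes $S\supset\{2,3,5,7\}$. A place $v$ of $\bL$ above a prime $\ell\notin S$ is normalized by $v(\ell)=1$, so its value group is $\Z$. For a tuple $\mathbf a$ of nonzero elements of $\bL$, let $\Odd(\mathbf a)$ be the set of these places at which some entry of $\mathbf a$ has positive odd valuation. Let $\rho(\mathbf a)$ be the product of the rational primes below $\Odd(\mathbf a)$. Write $\exp_k$ for the $k$-th iterate of the exponential function.

\begin{definition}\label{unif}
Let $\bL$ be a totally real Galois extension of $\Q$, unramified outside $S$. We call $\bL$ {\bf uniformly stable} if there is a $k$ such that
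\[
[\Q(x):\Q]\le \exp_k\bigl(\rho(f(x),1/f(x))\bigr)
\]
for every $x\in\bL$ with $f(x)$ totally positive.
\end{definition}

In other words, a twist of $E$ stops acquiring points at a layer of $\bL$ that is bounded in terms of the primes of the twist. We prove that uniform stability implies that $\Z$ is diophantine, and that the fields of Theorem \ref{main} are uniformly stable.

The obstacle in infinite degree is the following. The known definitions of $\Z$ in a number field rest on height inequalities whose constants depend on the field, whereas a variable ranging over $\bL$ has unbounded degree. We prove a height inequality that is uniform over totally real fields (Theorem \ref{height}). Its bound is a tower of exponentials, and we build a diophantine relation that grows faster.

The proof of Theorem \ref{main} quotes three results of 2026, stated in \S\ref{results}. One is the $abc$ theorem over number fields, announced by OpenAI \cite{OAIabc}. It is used only in Lemma \ref{abclemma}, and only for one number field depending on $\bL$. A reader who awaits its verification should regard Theorems \ref{main} and \ref{criterion} as conditional on that instance. Theorems \ref{stable} and \ref{height} use none of the three. Our method does not treat imaginary fields such as $\Q(\mu_{p^\infty})$; see \S\ref{questions}.

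\part{Existential definability and Hilbert's Tenth Problem}

\section{Hilbert's Tenth Problem over fields of algebraic numbers}\label{history}

Davis, Putnam, Robinson and Matiyasevich proved that every recursively enumerable subset of $\Z^n$ is diophantine, so that Hilbert's Tenth Problem over $\Z$ is unsolvable. The same negative answer holds over every ring in which $\Z$ is diophantine. Koymans--Pagano \cite{KP} and Alp\"oge--Bhargava--Ho--Shnidman \cite{ABHS} showed, by constructing rank stable abelian varieties, that this includes the ring of integers of every number field.

The problem over $\Q$ was answered negatively by OpenAI \cite{OAIQ}. That proof combines a height inequality with an existential formula excluding poles of odd order, a type of formula proposed by Pheidas \cite{Ph}. Bhargava and Burungale then defined $\Z$ in $\Q$ \cite{BB1} and in totally real number fields, and in all number fields using $abc$ \cite{BB2}; see \cite{BB1} for independent approaches. Pasten and Vidaux \cite{PV} showed that $abc$ and a rank stable elliptic curve make $\Q$ diophantine in a number field. The congruence argument of our \S\ref{capture} is modeled on theirs.

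For the fields of Theorem \ref{main}, Shlapentokh \cite{Sh} proved that the full first-order theory is undecidable. The first-order theory of the ring of integers of any abelian field is undecidable by \cite{MRS2}. Both results use universal quantifiers.

The use of modularity to bound heights goes back to Frey, Murty--Pasten \cite{MP} and von K\"anel \cite{vK}. Alp\"oge \cite{Alp} obtained computable bounds over totally real fields of odd degree, and \cite{BB2} gives a polynomial bound over each fixed totally real field. We need a bound of fixed exponential height as the field varies.

\section{Main theorems: diophantine definitions from uniform stability}\label{results}

\subsection*{Results for infinite extensions}

\begin{theorem}\label{criterion}
If $\bL$ is uniformly stable, then $\Z$ has a diophantine definition over $\bL$ by polynomials with integer coefficients.
\end{theorem}

\begin{theorem}\label{stable}
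Let $\bL$ be a real abelian field unramified outside $S$. There is a constant $c$ such that
\[
[\Q(x):\Q]\le c\,\rho(f(x),1/f(x))^c
\]
whenever $x\in\bL$ and $f(x)$ is totally positive. In particular $\bL$ is uniformly stable.
\end{theorem}

These are proved in \S\ref{capture} and \S\ref{towers}, and together they give Theorem \ref{main}. Taking coordinates in a $\Q$-basis and applying Matiyasevich's theorem, we also obtain:

\begin{corollary}
Let $\bL$ be as in Theorem \ref{main} and let $K\subset\bL$ be a number field. Every recursively enumerable subset of $K^n$, and in particular $K$ and $\oo_K$, is diophantine over $\bL$.
\end{corollary}

\subsection*{A uniform height bound}
Let $h$ denote the absolute logarithmic Weil height.

\begin{theorem}\label{height}
Let $q\ge5$ be prime. There are $G\in\Z[X]$, $\epsilon>0$ and positive integers $N,k$ with the following property. Let $K$ be any totally real number field unramified at $q$, and let $x\in K$ satisfy
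\[
|\sigma x|<\epsilon\ \text{ for all }\sigma:K\hookrightarrow\R,\qquad v(x)\ge N\ \text{ for all }v\mid q.
\]
Then $G(x)\ne0$ and $h(x)\le\exp_k(D)$. Here $D$ is the product of $|\disc K|$ and the rational primes below the places of $K$ at which $G(x)$ has positive odd valuation.
\end{theorem}

\subsection*{Three quoted results}

\begin{theorem}[{\cite[Lemma 2.1]{BB1}}]\label{BBparity}
Let $w\in\Q$ have square denominator. Suppose that $0<w<1$, that $v_2(w)\ge3$, and that the squarefree part of $w$ is $7$ modulo $8$. Then the equation
\begin{equation}\label{parityeq}
(1-w)(s^4-w^2)(t^4-w^2)=z^2
\end{equation}
has a solution $s,t,z\in\Q$.
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{BB2}}]\label{BBZ}
$\Z$ is diophantine over every totally real number field.
\end{theorem}

For $a$ in a number field $K$, $a\neq0$, put $N^{(1)}(a):=[K:\Q]^{-1}\sum_{v_\gp(a)>0}\log\mathbf N\gp$.

\begin{theorem}[$abc$ over number fields, \cite{OAIabc}]\label{abc}
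For every number field $K$ and $\eta>0$ there is a $c$ such that, for all $t\in K\setminus\{0,1\}$,
\[
(1-\eta)h(t)\le N^{(1)}(t)+N^{(1)}(1-t)+N^{(1)}(1/t)+c.
\]
\end{theorem}

\subsection*{Conventions}
The letter $c$ denotes positive constants depending only on the data fixed in each section. For $B\ge1$ we write $A\preccurlyeq B$ if $A\le\exp_k(B)$, with $k$ depending only on those data. This relation is transitive. Hensel's bound on the different gives
\begin{equation}\label{hensel}
|\disc K|\preccurlyeq [K:\Q]\prod_{\ell\mid\disc K}\ell
\end{equation}
for all number fields $K$, and Minkowski's bound gives $[K:\Q]\preccurlyeq|\disc K|$.

\section{Existential definitions}\label{exist}

A subset of $\bL^n$ is {\bf diophantine}, or has a {\bf diophantine definition}, if it is a projection of the set of $\bL$-solutions of finitely many polynomial equations over $\bL$. Such sets are closed under finite unions, finite intersections and projections. The condition $a\ne0$ is diophantine. So is total positivity, since by Siegel's theorem a nonzero element is totally positive exactly when it is a sum of four squares.

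\subsection*{Congruences at places of odd valuation}
In this section $\bL$ is unramified outside $S$.

\begin{definition}
Let $\Phi\subset\bL$ consist of $0$ and those $b$ for which there are a divisor $e\in\Z$ of $210$ and an element $u\in\bL$ such that \eqref{parityeq} is solvable in $\bL$ with
\[
w=16\,eb\,(1-ebu^2)^2 .
\]
For a tuple $\mathbf a=(a_i)$ of nonzero elements and $y\in\bL$, write $\mathbf a\triangleright y$ if $y^2/a_i\in\Phi$ for all $i$.
\end{definition}

For tuples of a given length, $\triangleright$ is a diophantine relation.

\begin{lemma}\label{parity}
\begin{enumerate}
\item Suppose $\mathbf a\triangleright y$. If $v$ lies above a prime outside $S$ and $v(a_i)$ is odd, then $2v(y)>v(a_i)$. In particular $v(y)>0$ for all $v\in\Odd(\mathbf a)$.
\item Suppose the $a_i$ are rational, and let $T$ consist of $2,3,5,7$ and the primes at which some $a_i$ is not a unit. Then $\mathbf a\triangleright y$ for every $y\in\Q$ with $v_p(y)\ge\max_i\{0,v_p(a_i)\}$ for all $p\in T$.
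\end{enumerate}
\end{lemma}

\begin{proof}
(1) It is enough to show that $v(b)$ is not negative and odd when $b\in\Phi$. Suppose it is. Then $v(ebu^2)\ne0$, so $v(1-ebu^2)\le0$, and $v(w)$ is negative and odd. Hence $v(1-w)$ is odd. Since $v(w^2)\equiv2\pmod4$, both $s^4-w^2$ and $t^4-w^2$ have finite even valuation. This contradicts \eqref{parityeq}.

(2) Assume $y\ne0$. Then $b=y^2/a_i$ has square denominator prime to $210$. Choose $e$ so that $eb>0$ and the squarefree part of $eb$ is $7$ modulo $8$. The denominator of $eb$ is again a square. Choose $u\in\Q$ integral at $2$ and at the primes where $eb$ has odd valuation, and so close to $(eb)^{-1/2}$ in $\R$ that $0<w<1$. Then $v_2(w)\ge4$, and $w$ is integral wherever its valuation is odd. Theorem \ref{BBparity} applies.
\end{proof}

\part{On the heights of totally real points}

\section{Arithmetic curves}

Let $\HH$ be the upper half plane and $\hF$ the stable Faltings height. The next proposition makes quantitative the rigidity of \'etale correspondences studied by Margulis and Mochizuki \cite{Mar,Moc}.

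\begin{proposition}\label{arith}
Let $X=\Gamma\backslash\HH$ be a compact Riemann surface of genus $g\ge2$, with $\Gamma\subset\mathrm{PSL}_2(\R)$ torsion-free. Suppose that $\Gamma$ has a conjugate $\Gamma'$ such that $\Gamma\cap\Gamma'$ has finite index $\delta$ in both groups, and that $\langle\Gamma,\Gamma'\rangle$ is not discrete. Then $X$ has a model over a number field of degree $\preccurlyeq g\delta$, and $\hF(\Jac X)\preccurlyeq g\delta$. The implied $k$ is absolute.
\end{proposition}

\begin{proof}
\emph{A finite set.} Let $\mathcal Z$ be the set of isomorphism classes of complex curves $X'$ of genus $g$ with the following property. There are a connected curve $Y$ and \'etale maps $p_1,p_2:Y\to X'$ of degree $\delta$ such that $u_1p_1\ne u_2p_2$ for all nonconstant $u_1,u_2:X'\to\PP^1$ of degree at most $84g^2$. Then $X\in\mathcal Z$, because a nonconstant meromorphic function on $\HH$ cannot be invariant under a nondiscrete group.

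Let $X'\in\mathcal Z$. The maps $p_i$ correspond to inclusions $\Gamma_Y\subset\Gamma_i$ of uniformizing groups. Suppose $\Delta=\langle\Gamma_1,\Gamma_2\rangle$ were discrete. By Hurwitz's bound, the two maps $X'\to\Delta\backslash\HH$ would have degree at most $84(g-1)$. Their target has genus at most $g$, so it carries a nonconstant function of degree at most $g+1$. Pulling this back contradicts the defining property. Thus the commensurator of $\Gamma_Y$ is not discrete, and by Margulis's theorem \cite{Mar} the groups $\Gamma_Y$ and $\Gamma_i$ are arithmetic. There are only finitely many conjugacy classes of arithmetic Fuchsian groups of a given signature \cite{Tak}. So $\mathcal Z$ is finite.

Call a function $u$ on $X'$ \emph{normalized} if it has a single pole, has least degree among nonconstant functions with a single pole, and has $0$ and $1$ among its branch values. The pole is then a Weierstrass point, $\deg u\le g$, and the pole determines $u$ up to an affine transformation. So each $X'$ has a finite, nonzero number of normalized functions. Let $\mathcal B\subset\C$ be the finite set of branch values of all normalized functions on all $X'\in\mathcal Z$.

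\emph{A formula for $\mathcal B$.} We claim that $\mathcal B$ is defined in the field $\C$ by a first-order formula without parameters, of length $\preccurlyeq g\delta$. Put $e=2\delta(g-1)+3$. Both $X'$ and $Y$ embed in $\PP^3$ with degree at most $e$, and are then cut out as schemes by forms of degree $e$. We quantify over the coefficients of a spanning list of such forms.

The zero set $Z$ of such a list has total degree at most $e^3$. So $Z$ is irreducible if and only if, whenever a product of two forms of degree $e^3$ vanishes on $Z$, one factor does. We require that $Z$ be irreducible and have more than one point, and that the Jacobian matrix have rank $2$ at every point of $Z$. Then $Z$ is a smooth connected curve.

A morphism of degree $j$ between two such curves, or from one to $\PP^1$, is the same as a closed subset of the product that is the graph of a map. In the Segre embedding this graph has degree at most $(j+1)e^3$, so it is cut out by forms of that degree. The degree of a morphism, its branch values, its number of poles and its being \'etale are all expressed by counting points in fibers. So is the genus, by the Riemann--Hurwitz formula. Every degree that occurs is at most $\max\{\delta,84g^2\}$. This proves the claim.

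\emph{Heights.} Quantifier elimination for algebraically closed fields can be carried out in doubly exponential time \cite{FGM}. Since $\mathcal B$ is finite, it therefore lies in the zero set of a nonzero integer polynomial whose degree and coefficients are $\preccurlyeq g\delta$.

Khadjavi's effective form of Belyi's theorem \cite{Kh} gives a Belyi map $\PP^1\to\PP^1$ of degree $\preccurlyeq g\delta$ sending $\mathcal B\cup\{\infty\}$ into $\{0,1,\infty\}$. Composing with a normalized function, we find that $X$ has a Belyi map of degree $b\preccurlyeq g\delta$. Javanpeykar's theorem \cite[Theorem 1.1.1]{Jav} gives $\hF(\Jac X)\le13\cdot10^6\,g\,b^5$. Finally, connected Belyi covers of degree $b$ with a marked point above $2$ have no automorphisms, and there are at most $(b!)^2$ of them. So each is defined over a field of degree at most $(b!)^2$.
\end{proof}

\section{A prepared family of abelian surfaces}

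Fix a prime $q\ge5$. Let $\oo$ be the ring of integers of $\Q(\sqrt{13})$. The prime $3$ splits in $\oo$; let $\lambda$ be a prime above it. Using Hilbert irreducibility, fix an elliptic curve $E_0/\Q$ with surjective mod $3$ representation, and with multiplicative reduction at $q$ and $v_q(\Delta_{E_0})=1$.

\begin{proposition}\label{family}
There are a smooth projective geometrically connected curve $C/\Q$, a non-isotrivial principally polarized abelian scheme $\mathcal A\to C$ of relative dimension $2$ with real multiplication by $\oo$, and a finite map $\varphi:C\to\PP^1$ over $\Q$, such that:
\begin{enumerate}
\item for each $P\in C(\bar\Q)$ we have $\mathcal A_P[\lambda]\cong E_0[3]$ over $\Q(P)$;
\item all ramification indices of $\varphi$ are at most $2$, and $\varphi$ is unramified above $0$ and $\infty$;
\item every point of $\varphi^{-1}(0)$ in $C(\C)$ is real;
\item every point of $\varphi^{-1}(0)$ in $C(\bar\Q_q)$ lies in $C(\Q_q)$ and in the open set $\Omega\subset C(\bar\Q_q)$ where $\mathcal A$ does not have potentially good reduction.
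\end{enumerate}
\end{proposition}

\begin{proof}
The different of $\oo$ has a totally positive generator, so $A_0=E_0\otimes\oo$ has a principal $\oo$-linear polarization. Consider principally polarized abelian surfaces $A$ with real multiplication by $\oo$, together with an $\oo$-linear symplectic isomorphism $A[3]\cong A_0[3]$. They have a fine moduli space over $\Q$, which is a twist of a smooth Hilbert modular surface \cite{Rap}. Let $Y$ be the component containing the rational point $y_0$ defined by $A_0$. It is geometrically connected, and its minimal compactification is a normal projective surface over $\Q$ with finite boundary \cite{Ch}.

A general hypersurface section of large degree through $y_0$ misses the boundary, and is smooth and geometrically connected. Take it for $C$, and let $\mathcal A$ be the universal surface. Then (1) holds.

The set $\Omega$ is open because reduction in the Satake compactification is locally constant, and $\Omega$ contains $y_0$. By Moret-Bailly's theorem \cite{MB}, there are infinitely many closed points of $C$ whose complex points all lie in $C(\R)$ and whose $\bar\Q_q$-points all lie in $\Omega\cap C(\Q_q)$. A sum of enough distinct such points is a very ample divisor.

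All divisors in its linear system that are close to it over $\R$ and over $\Q_q$ have the same properties. By weak approximation, the ones defined over $\Q$ are Zariski dense in the system. A general pencil has only simple ramification. So we may take $\varphi$ to be given by a general pencil, with one of these divisors as its fiber above $0$.
\end{proof}

\section{Proof of the uniform height bound}

\begin{proof}[Proof of Theorem \ref{height}]
Let $G\in\Z[X]$ be a squarefree polynomial whose roots are the branch values of $\varphi$. Near $0$, the map $\varphi$ has $\deg\varphi$ disjoint analytic sections, both over $\R$ and over $\Q_q$. Choose $\epsilon$ so that the real sections are defined on $(-\epsilon,\epsilon)$ and $G$ has no root there. Choose $N$ so that the $q$-adic sections converge on the disc $v(x)\ge N$ of $\bar\Q_q$ and take values in $\Omega$.

Choose a finite set of primes $S_1\supset\{2,3,q\}$ outside which three things hold: $C$ has a smooth proper model, $\mathcal A$ extends to an abelian scheme over it, and $\varphi$ extends to a tame cover with \'etale branch divisor $G=0$.

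Let $K$ and $x$ be as in the theorem. Take $P\in\varphi^{-1}(x)$ and put $K'=K(P)$. If $[K':\Q]$ is odd, replace $K'$ by $K'(\sqrt2)$. Put $n=[K':\Q]$, which is even, and $A=\mathcal A_P$.

\emph{Step 1: the field $K'$.} By the choice of $\epsilon$ and $N$, the field $K'$ is totally real and unramified at $q$, and $A$ does not have potentially good reduction at any place above $q$. On the other hand, $A$ has good reduction outside $S_1$.

By Proposition \ref{family}(2) and Abhyankar's lemma, $K'/K$ is unramified at a place $v$ outside $S_1$ unless $v(G(x))$ is positive and odd. Since $[K':K]\le2\deg\varphi$, \eqref{hensel} gives
\[
n\preccurlyeq D,\qquad |\disc K'|\preccurlyeq D.
\]

\emph{Step 2: modularity.} An inertia group at $q$ acts on $E_0[3]$ through a transvection. As $K'(\zeta_3)$ is unramified at $q$, its absolute Galois group contains all of these inertia groups. So that group acts on $E_0[3]$ through all of $\SL_2(\F_3)$.

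By the Langlands--Tunnell theorem, $E_0[3]$ is modular over $K'$. We now apply the lifting theorem of Kisin, Gee and Barnet-Lamb--Gee--Geraghty, in the form of \cite[Th\'eor\`eme 3.2.2]{BD} (see also \cite{Sn,FLS}). It states the following for a finitely ramified, totally odd, two-dimensional $3$-adic representation over a totally real field $K'$ that is de Rham with weights $\{0,1\}$. If its reduction is modular and is absolutely irreducible over $K'(\zeta_3)$, then it comes from a Hilbert eigenform of parallel weight two.

Thus $V_\lambda A$ comes from a cuspidal representation $\pi$ of parallel weight two. Its central character is trivial, since $\det V_\lambda A$ is the cyclotomic character. By local--global compatibility \cite{Car}, the level $\gn$ of $\pi$ divides the conductor of $A$, and $\pi$ is special at the places above $q$. The conductor is supported above $S_1$, with exponents at most $cn$ \cite{BK}. Hence $\mathbf N\gn\preccurlyeq D$.

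\emph{Step 3: a Shimura curve.} Fix $v_0\mid q$. Since $n$ is even, there is a quaternion algebra $B/K'$ ramified exactly at $v_0$ and at all but one of the real places. By the Jacquet--Langlands correspondence and \cite{Car}, the representation $V_\lambda A$ occurs in the Tate module of the Jacobian of the Shimura curve of $B$ with principal level $3\gn$. By Faltings's isogeny theorem \cite{Fal}, this Jacobian admits a nonzero homomorphism to $A$.

Each geometric component of the Shimura curve is covered by a compact curve $X=\Gamma\backslash\HH$, where $\Gamma$ is the group of elements of norm $1$ congruent to $1$ modulo $3\gn$ in a maximal order of $B$. This group is torsion-free. For one such $X$ there is a nonzero homomorphism $\Jac X\to A$ over $\bar\Q$. An elliptic curve has no real multiplication by $\oo$, so the $\oo$-span of the image is all of $A$. Therefore $A$ is a quotient of $(\Jac X)^2$.

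By Shimizu's formula \cite{Voi}, the area of $X$ is at most
\[
8\pi\,(4\pi^2)^{-n}\,\zeta_{K'}(2)\,|\disc K'|^{3/2}\,\mathbf Nv_0\cdot\mathbf N(3\gn)^4 .
\]
So the genus $g$ of $X$ satisfies $g\preccurlyeq D$.

Let $\gp$ be a prime of $K'$ above the least rational prime outside $S_1$, with uniformizer $\varpi$. By strong approximation there is a $\gamma\in B$ of norm $1$ with two properties. Away from $\gp$, it is integral and congruent to $1$ modulo $3\gn$. At $\gp$, it lies in the double coset of $\mathrm{diag}(\varpi,\varpi^{-1})$.

Put $\Gamma'=\gamma\Gamma\gamma^{-1}$. Then $\Gamma\cap\Gamma'$ contains the principal congruence subgroup of level $\gp^2$ in $\Gamma$. So it has index $\delta\le(\mathbf N\gp)^8\preccurlyeq D$ in $\Gamma$, and the same index in $\Gamma'$ by comparing areas. The groups $\Gamma$ and $\Gamma'$ are dense in two distinct maximal compact subgroups of $\SL_2(K'_\gp)$, so they generate a group that is unbounded at $\gp$. That group cannot contain $\Gamma$ with finite index, so it is not discrete in $\mathrm{PSL}_2(\R)$. Proposition \ref{arith} shows that $X$ is defined over a field of degree $\preccurlyeq D$, and that $\hF(\Jac X)\preccurlyeq D$.

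\emph{Step 4: the height of $x$.} Homomorphisms between abelian varieties are defined over the field of their $3$-torsion points \cite{Sil}. So over a number field $K''$ of degree $\preccurlyeq D$, the variety $J=(\Jac X)^2$ is isogenous to a product $A\times A'$.

By Gaudron--R\'emond \cite[Th\'eor\`eme 1.4]{GR}, the isogeny can be chosen with degree $\kappa$ bounded by an explicit power of $(14\dim J)[K'':\Q]\max\{1,\hF(J)\}$, the exponent being polynomial in $\dim J$. Thus $\kappa\preccurlyeq D$. We have
\[
\hF(A)+\hF(A')\le\hF(J)+\tfrac12\log\kappa,
\]
and Bost's bound gives $\hF(A')\ge-c\dim A'$. Hence $\hF(A)\preccurlyeq D$.

The family $\mathcal A$ is non-isotrivial. So the comparison of Faltings and moduli heights \cite{Fal,Paz} gives $h(\varphi(P))\le c\max\{1,\hF(\mathcal A_P)\}$ for all $P\in C(\bar\Q)$. Therefore $h(x)\preccurlyeq D$.
\end{proof}

\part{Proof of the definability theorem}

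Throughout this part $\bL$ is a fixed uniformly stable field.

\section{Large moduli}

\subsection*{A stable elliptic curve}
Torsion points of $E$ of degree at most $2$ are finite in number. So we can fix a positive integer $d$, a value of $f$, such that
\[
E_d:\ y^2=x(x-d)(x-64d)
\]
has a rational point $P_0$ of infinite order.

\begin{lemma}
There is a number field $K_0\subset\bL$ with $E_d(\bL)=E_d(K_0)$.
\end{lemma}

\begin{proof}
If $(x,y)\in E_d(\bL)$ and $y\ne0$, then $f(x/d)=y^2/d^3$ is totally positive and lies in $d\,\bL^{\times2}$. By Definition \ref{unif}, the degree of the point is bounded. By Hermite's theorem, $\bL$ has only finitely many subfields of bounded degree.
\end{proof}

Let $r$ be the rank of $E_d(K_0)$. Put $z=-x/y$ and $E^\circ=E_d(\bL)\setminus E_d[2]$, and define
\[
\mathcal R:=\{z(U)/z(V):U,V\in E^\circ\}.
\]
This is a diophantine subset of $\bL$, contained in $K_0$.

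For any finite set of primes $T$, the nonzero multiples $V$ of $P_0$ accumulate at $O$ in $\prod_{p\in T}E_d(\Q_p)$. As $V\to O$ we have $z(aV)/z(bV)\to a/b$ for nonzero integers $a,b$. Hence
\begin{equation}\label{dense}
\mathcal R\cap\Q\ \text{ is dense in }\ \textstyle\prod_{p\in T}\Q_p .
\end{equation}

\begin{lemma}[cf.\ {\cite[\S2]{PV}}]\label{abclemma}
For $t\in K_0$ we have $h(t)\le\log\rho(t^6+1)+c$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{abc} over $K_0$ to the values of a Belyi map, as in \cite{Elk}. This gives $(4-\frac12)h(t)\le N^{(1)}(t^6+1)+c$. A positive valuation is either odd or at least $2$, so
\[
2N^{(1)}(t^6+1)\le h(t^6+1)+\log\rho(t^6+1)+c\le6h(t)+\log\rho(t^6+1)+c.\qedhere
\]
\end{proof}

\subsection*{A relation of exponential growth}
The following construction adapts Matiyasevich's divisibility lemma for Fibonacci numbers to a group of arbitrary rank.

\begin{definition}
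Write $\mathbf a\to\mathbf a'$ if there are $V_0,\dots,V_r\in E^\circ$, with $x_i=x(V_i)$, such that
\[
\mathbf a\triangleright\frac1{x_0},\qquad \mathbf a\triangleright\frac{x_{i-1}}{x_i}\quad(1\le i\le r),\qquad \mathbf a'=(x_0^6+1,\dots,x_r^6+1).
\]
\end{definition}

This relation is diophantine. The entries of $\mathbf a$ may be any nonzero elements of $\bL$, while those of $\mathbf a'$ lie in $K_0^\times$.

\begin{proposition}\label{growth}
\begin{enumerate}
\item For every rational tuple $\mathbf a$ there is a rational tuple $\mathbf a'$ with $\mathbf a\to\mathbf a'$.
\item There is a constant $W_0$ such that, if $\mathbf a\to\mathbf a'\to\mathbf a''$ and $\rho(\mathbf a)\ge W_0$, then $\rho(\mathbf a'')\ge\exp\rho(\mathbf a)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $T$ be as in Lemma \ref{parity}(2). Choose successively multiples $V_0,\dots,V_r$ of $P_0$, with $V_0$ sufficiently close to $O$ at the primes of $T$ and each later point sufficiently closer than the one before.

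(2) Suppose $\mathbf a\to\mathbf a'$, and put $H=1+\max_ih(x_i)$. In a fixed basis of $E_d(K_0)$ modulo torsion, the coordinates of the $V_i$ are at most $cH^{1/2}$ in absolute value. There are $r+1$ points, so Cramer's rule gives a nontrivial relation
\[
\sum_{i=0}^rn_iV_i=O,\qquad n_i\in\Z,\quad|n_i|\le cH^{r/2}.
\]
Let $j$ be the least index with $n_j\ne0$.

Let $v\in\Odd(\mathbf a)$ lie above $\ell$. Lemma \ref{parity}(1) gives $0>v(x_0)>\dots>v(x_r)$. So the $V_i$ lie in the formal group at $v$, and the numbers $v(z(V_i))$ strictly increase with $i$. Since $\ell$ is odd and unramified,
\[
v(n_j)+v(z(V_j))=v(z(n_jV_j))=v\Bigl(z\Bigl(-\sum_{i>j}n_iV_i\Bigr)\Bigr)>v(z(V_j)).
\]
Thus $\ell\mid n_j$. As $j$ does not depend on $v$, we get $\rho(\mathbf a)\le|n_j|\le cH^{r/2}$.

By Lemma \ref{abclemma}, $H\le\log\rho(\mathbf a')+c$. So $\log\rho(\mathbf a')\ge\rho(\mathbf a)^{1/r}$ once $\rho(\mathbf a)$ is large. Applying this twice proves (2).
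\end{proof}

\section{Capturing a subfield by congruences}\label{capture}

Fix a prime $q\notin S$, and take $G,\epsilon,N$ from Theorem \ref{height}. We may assume that $\epsilon$ is rational and less than $1$. Fix an integer $W\ge W_0$ that is a product of distinct primes outside $S$. Call $x\in\bL$ {\bf admissible} if
\[
x\text{ and }\epsilon-x\text{ are totally positive},\qquad q^{2N-1}\triangleright x .
\]
For such $x$, the element $f(x)$ is totally positive and $G(x)\ne0$. Put
\[
\mathbf a(x):=\bigl(W,\ f(x),\ 1/f(x),\ G(x)\bigr).
\]

\begin{lemma}\label{bound}
For admissible $x$ we have $h(x)\preccurlyeq\rho(\mathbf a(x))$.
\end{lemma}

\begin{proof}
Let $K=\Q(x)$. By uniform stability $[K:\Q]\preccurlyeq\rho(\mathbf a(x))$. Since $K$ is unramified outside $S$, \eqref{hensel} gives $|\disc K|\preccurlyeq\rho(\mathbf a(x))$. By Lemma \ref{parity}(1), $v(x)\ge N$ for all $v\mid q$. So Theorem \ref{height} applies, with $D\le c\,|\disc K|\,\rho(\mathbf a(x))$.
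\end{proof}

By the lemma, we can fix $k\ge1$ such that every admissible $x$ satisfies
\begin{equation}\label{choosek}
[K_0:\Q]\,(2h(x)+\log2)<\exp_{k-1}\rho(\mathbf a(x)).
\end{equation}
Let $\mathcal X$ be the set of admissible $x$ for which there are tuples $\mathbf a_1,\dots,\mathbf a_{2k}$ and an element $\beta\in\mathcal R$ with
\[
\mathbf a(x)\to\mathbf a_1\to\dots\to\mathbf a_{2k},\qquad \mathbf a_{2k}\triangleright(x-\beta).
\]
The set $\mathcal X$ is diophantine over $\bL$.

\begin{proposition}\label{X}
The set $\mathcal X$ contains every admissible rational number, and $\mathcal X\subset K_0$.
\end{proposition}

\begin{proof}
Let $x$ be rational and admissible. Proposition \ref{growth}(1) provides rational tuples $\mathbf a_i$. Then \eqref{dense} and Lemma \ref{parity}(2) provide $\beta$.

Now let $x\in\mathcal X$. Since $\rho(\mathbf a(x))\ge W\ge W_0$, Proposition \ref{growth}(2) gives
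\begin{equation}\label{big}
\log\rho(\mathbf a_{2k})\ge\exp_{k-1}\rho(\mathbf a(x)).
\end{equation}
The entries of $\mathbf a_{2k}$ lie in $K_0$. So $\Odd(\mathbf a_{2k})$ consists of all the places of $\bL$ above a certain finite set $\mathcal P$ of primes of $K_0$, and $\prod_{\gp\in\mathcal P}\mathbf N\gp\ge\rho(\mathbf a_{2k})$. At each of these places $v(x-\beta)>0$.

Suppose that $\sigma x\ne x$ for some $\sigma\in\Gal(\bL/K_0)$. As $\sigma$ fixes $\beta$ and permutes the places above $\mathcal P$, we have $v(x-\sigma x)\ge1$ at all of them. Therefore
\[
\frac{\log\rho(\mathbf a_{2k})}{[K_0:\Q]}\le h(x-\sigma x)\le2h(x)+\log2 .
\]
This contradicts \eqref{choosek} and \eqref{big}. So $x\in K_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
Let $\mathcal D=\{x/x':x,x'\in\mathcal X\}$, a diophantine subset of $\bL$ contained in $K_0$. Let $j$ be a positive integer and $p$ a sufficiently large prime. By Lemma \ref{parity}(2), both $q^{2N}/p$ and $jq^{2N}/p$ are admissible. Hence $j\in\mathcal D$.

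Write $K_0=\Q(\theta)$. Then $K_0$ is the set of elements
\[
\frac1t\sum_{0\le i<[K_0:\Q]}(s_i-s_i')\,\theta^i,\qquad t,s_i,s_i'\in\mathcal D,
\]
so $K_0$ is diophantine over $\bL$. In the definition of $\Z$ over $K_0$ given by Theorem \ref{BBZ}, restrict every variable to $K_0$. The result is a diophantine definition of $\Z$ over $\bL$, with coefficients in $\Q(\theta)$.

Finally, replace $\theta$ by a new variable required to be a root of the minimal polynomial of $\theta$. Each such root is $\sigma\theta$ for some $\sigma\in\Gal(\bL/\Q)$, and the conjugate equations define $\sigma(\Z)=\Z$. Clearing denominators gives integer coefficients.
\end{proof}

\part{Diophantine stability in abelian fields: results and questions}

\section{Uniform stability in cyclotomic towers}\label{towers}

Let $\bL$ be real abelian and unramified outside $S$. Put $m=2\prod_{p\in S}p$, so that $\bL\subset\Q(\mu_{m^\infty})$.

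We bound the rank of a twist of $E$ by $2$-descent, and then use the fact that an element of large order cannot act faithfully in small dimension. The curve $E$ is chosen so that the real places control one descent coordinate and the $2$-adic places control the other. This is the configuration in Greenberg's criterion for $\mu=0$ at the prime $2$ \cite[Proposition 5.14]{Gr}.

\begin{lemma}\label{class}
Let $K\subset\bL$ have degree $n$.
\begin{enumerate}
\item The $2$-rank $\kappa$ of the narrow class group of $K$ is at most $c(1+\log n)$.
\item There are at most $\ell^{\phi(m)}$ primes of $K$ above any prime $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A subgroup of index $n$ in $\prod_{p\in S}\Z_p^\times$ contains all $n$-th powers. So $K\subset F_j:=\Q(\mu_{m^j})$ with $j=1+\lfloor\log_2n\rfloor$. Since $F_j$ is totally complex, the narrow class number of $K$ divides $[F_j:K]$ times the class number of $F_j$.

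We use Friedman's theorem \cite{Fr}, which extends theorems of Ferrero and Washington. In the cyclotomic $\Z_{p_1}\times\dots\times\Z_{p_s}$-extension of an abelian number field, it says that the $p_i$-adic valuation of the class number is an affine function of the $p_i$-level once all levels are large. Thus the class number of $F_j$ has $2$-adic valuation at most $cj$. The same is true of $[F_j:K]$.

(2) For $p\in S$ with $p\ne\ell$, put $a_p=v_p(\ell^{\phi(m)}-1)$. The decomposition group at $\ell$ contains $\prod_{p\ne\ell}(1+p^{a_p}\Z_p)$, and also $\Z_\ell^\times$ if $\ell\in S$. Its index is therefore at most $\prod p^{a_p}\le\ell^{\phi(m)}$.
\end{proof}

\begin{lemma}\label{order}
Let $\gamma$ be an element of finite order in $\GL_s(\F_2)$ or $\GL_s(\Z)$. If the order of $\gamma$ is divisible only by primes dividing $m\phi(m)$, then it is at most $c(s+1)^c$.
\end{lemma}

\begin{proof}
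It is enough to show that an element of prime power order $p^e>1$ has $p^e\le cs$. Over $\Z$ we have $\phi(p^e)\le s$. Over $\F_2$ with $p=2$, the element is unipotent and $2^{e-1}<s$. Over $\F_2$ with $p$ odd, $s$ is at least the order of $2$ modulo $p^e$, which is at least $p^e/c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Put $K=\Q(x)$, $n=[K:\Q]$, $d=f(x)$ and $M=m\,\rho(d,1/d)$. Let $T$ be the set of primes of $K$ dividing $M$, and put $t=\#T$. By Lemma \ref{class},
\begin{equation}\label{R}
R:=t+\kappa\le M^{\phi(m)}+c(1+\log n).
\end{equation}

\emph{Two groups of square classes.} Let $U\subset K^\times/K^{\times2}$ consist of the classes with even valuation outside $T$. Let $U_+\subset U$ be the subgroup of totally positive classes. Let $U_2\subset U$ be the subgroup of classes that are squares at all places above $2$. In each of $U_+$ and $U_2$, the classes with even valuation everywhere have codimension at most $t$.

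For $U_+$, these classes map to the $2$-torsion of the class group, with kernel the totally positive units modulo squares. That kernel has the same order as the kernel of the map from the narrow class group to the class group, which is at most $2^\kappa$. For $U_2$, these classes define quadratic extensions unramified at all finite places. Hence
\[
\dim U_+\le t+2\kappa,\qquad\dim U_2\le t+\kappa .
\]
The class of $d$ lies in $U_+$.

\emph{The rank.} Let $\Lambda\subset E(\bar\Q)$ be the group consisting of $O$ and the points $(X,Y)$ with $X\in K$ and $Y\in K\sqrt d$. It is the group of $K$-points of the twist of $E$ by $d$, and it contains $P=(x,\sqrt d)$. The twist has good reduction outside $T$. So $2$-descent embeds $\Lambda/2\Lambda$ in $U\times U$, by
\[
(X,Y)\longmapsto\bigl(dX,\ d(X-1)\bigr)\qquad(Y\ne0).
\]
If $\Lambda$ has positive rank, every class has a representative with $Y\ne0$.

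At a real place $f(X)>0$, so $X>0$. Thus $dX\in U_+$.

Let $v\mid2$. Elements of $1+8\oo_v$ are squares in $K_v$. If $v(X)\le v(8)$, then $X(X-64)$ is a square in $K_v$, and hence so is $d(X-1)$. If $v(X)>v(8)$, then $1-X$ is a square, and $d(X-1)$ has the class of $-d$. So the second coordinates lie in a group that contains $U_2$ with codimension at most $t$. We conclude that
\[
\operatorname{rank}\Lambda\le3R .
\]

The torsion of $\Lambda$ has order at most $c$. Indeed $j(E)$ is not integral at $2$, so $E$ has no complex multiplication. By Serre's theorem \cite{Ser}, the image of $\Gal(\bar\Q/\Q^{\mathrm{ab}})$ is open in $\SL_2(\hat\Z)$. So only finitely many torsion points of $E$ have $X\in\Q^{\mathrm{ab}}$.

\emph{The Galois action.} Let $\sigma\in\Gal(K/\Q)$. All prime factors of $2n$ divide $m\phi(m)$. The set $T$ is Galois stable, so $\sigma$ acts on $U_+$, with order $a\le cR^c$ by Lemma \ref{order}.

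Let $\tau\in\Gal(\bar\Q/\Q)$ extend $\sigma^a$. Then $\tau$ fixes the square class of $d$, so it preserves $\Lambda$, and $\tau^{2n}$ acts trivially on $\Lambda$. By Lemma \ref{order}, $\tau$ acts on $\Lambda/\Lambda_{\mathrm{tors}}$ with order $b\le cR^c$. The orbit of $P$ under $\tau^b$ lies in $P+\Lambda_{\mathrm{tors}}$. So the orbit of $x$ under $\sigma$ has at most $c\,ab$ elements. Since $x$ generates $K$, the order of $\sigma$ is at most $cR^c$.

The abelian group $\Gal(K/\Q)$ is generated by $\#S+1$ elements, so $n\le cR^c$. With \eqref{R}, this gives $n\le c(M+\log n)^c$, and therefore $n\le cM^c$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Questions}\label{questions}

Total reality is essential in Step 3 of the proof of Theorem \ref{height}, since there are no Shimura curves attached to an imaginary base field.

\begin{question}
Is $\Z$ diophantine over the field $\Q(\mu_{p^\infty})$? Is there an analogue of Theorem \ref{height} for CM fields?
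\end{question}

Theorem \ref{criterion} does not assume that $\bL$ is abelian. It would apply to every field for which the next question has a positive answer.

\begin{question}
Is the cyclotomic $\Z_p$-extension of every totally real Galois number field uniformly stable?
\end{question}

Mazur, Rubin and Shlapentokh \cite{MRS} are led by modular symbols to expect abelian varieties with finitely generated, infinite Mordell--Weil groups over certain subfields of finite index in the maximal real abelian field. Every prime ramifies in those fields, so neither Lemma \ref{parity} nor Theorem \ref{stable} is available there.

\begin{question}
Is Hilbert's Tenth Problem unsolvable over those fields, or over $\Q^{\mathrm{ab}}$?
\end{question}

\end{document}
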